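\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Positive and negative moments of convex measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that, for $1\leq p<r$, every $(-1/r)$-concave random
vector $X$ in a finite dimensional normed space satisfies
$$
 (\E\|X\|^p)^{1/p}\leq C\left(\Big(\frac{r}{r-p}\Big)^2(\E\|X\|^{-p})^{-1/p}
 +\sigma_p(X)\right),
$$
with $\sigma_p(X)$ the weak $p$-th moment and $C$ an absolute constant.
The Euclidean case contains both moment estimates for convex measures of
Adamczak, Gu\'edon, Lata{\l}a, Litvak, Oleszkiewicz, Pajor and
Tomczak-Jaegermann. The proof relies only on Borell's description of convex
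measures and on Pr\'ekopa's theorem.
\end{abstract}

\noindent{\bf Math. Subject Classification:} 60E15, 46B06, 52A23.

\smallskip

\noindent{\bf Key Words and Phrases:} convex measures, weak moments,
negative moments, Paouris' inequality, Anderson's inequality.

\section{Introduction}

Consider a random vector $X$ in a finite dimensional normed space
$(E,\|\cdot\|)$, and write $\|\cdot\|^*$ for the dual norm. The strong and
the weak moments of $X$ are
$$
 M_q(X)=(\E\|X\|^q)^{1/q}\quad(q\neq0),\qquad
 \sigma_p(X)=\sup_{\|\varphi\|^*\leq1}(\E|\varphi(X)|^p)^{1/p}\quad(p>0).
$$
For $p\geq1$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
 M_{-p}(X)\leq\E\|X\|\leq M_p(X).
\end{equation}
This note is about reversing these two inequalities at the cost of a weak
moment, that is, about the estimates
\begin{align}
 M_p(X)&\leq C_1\,\E\|X\|+C_2\,\sigma_p(X),\label{eq:pos}\\
 M_{-p}(X)&\geq C_1^{-1}\big(\E\|X\|-C_2\,\sigma_p(X)\big).\label{eq:neg}
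\end{align}

For log-concave vectors and the Euclidean norm, both go back to Paouris
\cite{Pa,Pa2}, and a short proof of (\ref{eq:pos}) was found in \cite{short}.
Lata{\l}a \cite{La} conjectured that (\ref{eq:pos}) holds for log-concave
vectors and all norms. A recent preprint of Zhang \cite{Zh} proves this, even
with $C_1=1$, by means of displacement convexity of entropy and mutual
information.

Borell's convex measures form a larger class, in which tails may decay
polynomially. Given $r>0$, a random vector with law $\mu$ is
$(-1/r)$-concave if
$$
 \mu((1-\theta)A+\theta B)^{-1/r}\leq(1-\theta)\mu(A)^{-1/r}+\theta\mu(B)^{-1/r}
$$
whenever $0<\theta<1$ and $A,B$ are compact sets of positive measure. The
theorem of Adamczak, Gu\'edon, Lata{\l}a, Litvak, Oleszkiewicz, Pajor and
Tomczak-Jaegermann \cite{source} concerns such vectors in Euclidean space,
with $r\geq(1+\eps)p$. It asserts (\ref{eq:pos}), and also (\ref{eq:neg}) for
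centered $X$, where $C_2$ is absolute and $C_1$ depends on $\eps$ alone.

The two estimates have separate proofs in \cite{source}, and we know of no
others for convex measures. Both start from a study of the level sets of the
densities of $\lceil p\rceil$-dimensional marginals. The first continues
through a general sufficient condition, called $H(p,\lambda)$, using Gaussian
concentration and Gordon's minimax theorem \cite{Go}. The second uses
integration over the Grassmannian, the Rogers--Shephard inequality and the
theorem of Klartag and Vershynin \cite{KV} on diameters of random sections.

\smallskip

In Theorem~\ref{thm:main} we compare the two ends of (\ref{eq:jensen})
directly. Both estimates follow at once (Corollary~\ref{cor:both}), for every
norm, without centering and with a better dependence on $\eps$. None of the
tools just listed is needed. In particular, we neither use nor reprove the
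criterion involving $H(p,\lambda)$. No moment comparison for log-concave
vectors is assumed either.

The proof has three steps. We write $X=Y/T$, where $Y$ is log-concave and $T$
is a positive random variable (Lemma~\ref{lem:quotient}). Conditioning on the
sum of two independent copies of $Y$, we show that a ball centered at $Y/2$
rarely has much smaller measure than a comparable ball centered at the origin
(Lemma~\ref{lem:shift}). This is the main observation. It yields a pointwise
bound for $\|Y\|$ by an average of linear forms (Lemma~\ref{lem:pointwise}),
which we then divide by $T$.

\section{Preliminaries}

The closed ball of $E$ with center $z$ and radius $a$ is denoted by $B(z,a)$.
For a real random variable $Z$ we put $\|Z\|_{L_q}=(\E|Z|^q)^{1/q}$. If
$\E\|X\|^{-p}=\infty$, then $M_{-p}(X)=0$. A non-negative function is
log-concave if its logarithm, with values in $[-\infty,\infty)$, is concave.

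Two classical results will be used.

\smallskip

\noindent{\it Borell's characterization} \cite{Bo1,Bo2}. If a $(-1/r)$-concave
vector in $\R^k$ is not supported by a proper affine subspace, then it has a
density $f^{-(k+r)}$ with $f:\R^k\to(0,\infty]$ convex. Its moments of order
$0<p<r$ are finite.

\smallskip

\noindent{\it Pr\'ekopa's theorem} \cite{Pr}. Integrating a log-concave
function over some of its variables gives a log-concave function of the others.

\smallskip

Consequently, a surjective linear image of a vector with a log-concave density
again has a log-concave density. Also, if a probability $\nu$ on $E$ has a
log-concave density, then the continuous function $z\mapsto\nu(B(z,a))$ is
log-concave. If in addition $\nu$ is symmetric, this function is even, and
hence
\begin{equation}\label{eq:anderson}
 \nu(B(z,a))\leq\nu(B(0,a))\qquad\text{for all }z\in E.
\end{equation}
This is the log-concave case of Anderson's inequality \cite{An}.

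\section{Convex vectors as quotients}

The next lemma is modelled on the representation of a Student vector as a
Gaussian vector divided by a scalar, although here the numerator and the
denominator need not be independent. Applying Pr\'ekopa's theorem to the
perspective $tf(y/t)$ of a convex function is a known device; see for example
\cite{FMW}.

\begin{lemma}\label{lem:quotient}
Let $r>1$ and let $X$ be a non-constant $(-1/r)$-concave vector whose support
linearly spans $E$. On a possibly larger probability space there is a random
variable $T>0$ such that $Y=TX$ has a log-concave density on $E$ and
\begin{equation}\label{eq:T}
 \E T^q\leq(1+q/r)^q\qquad\text{whenever }q>-r\text{ and }|q|\geq1.
\end{equation}
\end{lemma}

\noindent{\bf Proof. }
Parametrizing the affine hull of the support, write $X=LX_0+x_0$, where
$L:\R^k\to E$ is linear, $x_0\in E$, and $X_0$ has density $f^{-(k+r)}$ with
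$f$ convex. This density is the $x$-marginal of
$$
 \Gamma(k+r)^{-1}\,t^{k+r-1}e^{-tf(x)},\qquad x\in\R^k,\ t>0,
$$
which we take as the joint density of $(X_0,T)$. Then $(TX_0,T)$ has density
$$
 \Gamma(k+r)^{-1}\,t^{r-1}e^{-tf(y/t)},\qquad y\in\R^k,\ t>0.
$$
It is log-concave, because $r>1$ and $tf(y/t)$ is jointly convex in $(y,t)$.
The linear map $(y,t)\mapsto Ly+tx_0$ is onto $E$ and sends $(TX_0,T)$ to $Y$,
so $Y$ has a log-concave density.

By Pr\'ekopa's theorem, $T$ has density $t^{r-1}h(t)$ with $h$ positive and
log-concave on $(0,\infty)$. In particular $T$ is log-concave and has a finite
mean. Multiplying $T$ by a constant preserves all these properties, so we may
take $\E T=1$. Now (\ref{eq:T}) is an elementary comparison with the gamma
distribution, proved in Lemma~\ref{lem:gamma}.
\qed

\section{Strong, weak and negative moments}

\begin{theorem}\label{thm:main}
Let $1\leq p<r$ and let $X$ be a $(-1/r)$-concave random vector in a finite
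dimensional normed space. Then
$$
 M_p(X)\leq C\left(\Big(\frac r{r-p}\Big)^2M_{-p}(X)+\sigma_p(X)\right),
$$
where one may take $C=1600e$.
\end{theorem}

The letter $C$ keeps this value from now on; it has not been optimized.

We begin with the estimate for shifted balls. Its proof exploits the symmetry
of $g(u+v)g(u-v)$ in $v$. For indicator functions this is the symmetry of
$K\cap(2u-K)$, familiar from the study of non-symmetric convex bodies (see
\cite{MP}).

\begin{lemma}\label{lem:shift}
Let $Y$ have law $\nu$ and a log-concave density $g$ on $E$. Let $a>0$ be such
that $m=\nu(B(0,a))>0$, and put $F(y)=\nu(B(y/2,4a))/m$. Then
$$
 \PP(F(Y)<\delta)\leq\delta\qquad\text{for every }\delta>0.
$$
\end{lemma}

\noindent{\bf Proof. }
Consider the open sets $A=\{F<\delta\}$ and $S=\frac12A+B(0,a)$. Let $Y'$ be
an independent copy of $Y$ and put
$$
 U=(Y+Y')/2,\qquad V=(Y-Y')/2.
$$
Given $U=u$, the density of $V$ is proportional to $g(u+v)g(u-v)$, so it is
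even and log-concave. Since $Y'=U-V$, applying (\ref{eq:anderson})
conditionally on $U$ gives
\begin{align*}
 m\,\nu(A)=\PP(Y\in A,\ \|Y'\|\leq a)
 &\leq\PP(U\in S,\ \|V-U\|\leq a)\\
 &\leq\PP(U\in S,\ \|V\|\leq a).
\end{align*}
On the last event $\|Y-Y'\|\leq2a$, and $\|Y'-y/2\|\leq2a$ for some $y\in A$,
so that $B(Y',2a)\subset B(y/2,4a)$. This event therefore implies
$$
 Y\in B(Y',2a)\qquad\text{and}\qquad\nu(B(Y',2a))<\delta m.
$$
Conditioning on $Y'$ shows that its probability is at most $\delta m$. Hence
$\nu(A)\leq\delta$.
\qed

\medskip

\noindent{\bf Remark. }
If $t>0$ and $\|y\|>8a+2t$, then $B(y/2,4a)$ lies in a half-space
$\{\varphi>t\}$ with $\|\varphi\|^*=1$. So the lemma already gives
$$
 \PP(\|Y\|\leq a)\,\PP(\|Y\|>8a+2t)\leq\sup_{\|\varphi\|^*\leq1}\PP(\varphi(Y)>t).
$$
When $a$ is a median of $\|Y\|$, this is a tail comparison of the kind obtained
by entropy methods in \cite[Corollary~2.4]{Zh}.

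\medskip

Next we apply Lemma~\ref{lem:shift} at a radius supplied by a negative moment.

\begin{lemma}\label{lem:pointwise}
Let $p\geq1$, let $Y$ have a log-concave density on $E\neq\{0\}$, and let
$b>M_{-2p}(Y)$. There are a probability $\pi$ on the dual unit ball and a
function $\xi:E\to[0,\infty]$, with $\PP(\xi(Y)>t)\leq e^{-t}$ for all
$t\geq0$, such that for every $y\in E$
\begin{equation}\label{eq:pointwise}
 \|y\|\leq C\left(\int|\varphi(y)|^p\,d\pi(\varphi)\right)^{1/p}
 +64\,b\left(1+\frac{\xi(y)}p\right).
\end{equation}
\end{lemma}

\noindent{\bf Proof. }
Let $\nu$ be the law of $Y$ and $m(a)=\nu(B(0,a))$. There is $a\in(0,2b]$ with
\begin{equation}\label{eq:doubling}
 m(20a)<800^p\,m(a).
\end{equation}
Indeed, otherwise $m(20^{1-j}\cdot2b)\leq800^{-jp}$ for all $j\geq1$. Splitting
$E$ at the radii $20^{-j}\cdot2b$, $j\geq0$, we would get
$$
 \E\|Y\|^{-2p}\leq(2b)^{-2p}\Big(1+\sum_{j\geq1}400^{jp}\,800^{-jp}\Big)<b^{-2p},
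$$
contrary to the choice of $b$.

Fix such an $a$; note that $m(a)>0$. Take $F$ from Lemma~\ref{lem:shift} and
put $\xi=\max\{0,-\log F\}$. That lemma gives the required tail bound for
$\xi(Y)$. Since $F$ is log-concave and $F(0)\geq1$, the function $\xi$ is
convex and $\xi(0)=0$.

The norm is differentiable at almost every $w$, and its derivative $\varphi_w$
satisfies $\|\varphi_w\|^*=1$ and $\varphi_w(w)=\|w\|$. (In Euclidean space
$\varphi_w$ is the scalar product with $w/\|w\|$.) Let $\pi$ be the law of
$\varphi_W$, where $W$ is distributed as $Y$ conditioned to lie in $B(0,20a)$.

If $\|y\|\leq32a(1+\xi(y)/p)$, then (\ref{eq:pointwise}) holds because
$a\leq2b$. Otherwise $\theta=32a/\|y\|$ is less than $1$, and
$\xi(\theta y)\leq\theta\xi(y)\leq p$. The point $z=\theta y/2$ has norm $16a$,
so $B(z,4a)\subset B(0,20a)$. By (\ref{eq:doubling}),
$$
 \PP(W\in B(z,4a))=\frac{F(\theta y)\,m(a)}{m(20a)}\geq(800e)^{-p}.
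$$
For almost every $w\in B(z,4a)$ we have
$\varphi_w(z)\geq\|w\|-4a\geq8a=\|z\|/2$, and so $\varphi_w(y)\geq\|y\|/2$ by
homogeneity. Thus $\E|\varphi_W(y)|^p\geq(\|y\|/C)^p$, and
(\ref{eq:pointwise}) holds in this case too.
\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{thm:main}. }
If $X$ is constant, then $M_p(X)=\sigma_p(X)$. Otherwise replace $E$ by the
linear span of the support of $X$, which leaves $\sigma_p(X)$ unchanged by the
Hahn--Banach theorem. Take $Y=TX$ from Lemma~\ref{lem:quotient} and let
$b>M_{-2p}(Y)$. Evaluating (\ref{eq:pointwise}) at $Y$ and dividing by $T$, we
get
$$
 \|X\|\leq C\left(\int|\varphi(X)|^p\,d\pi(\varphi)\right)^{1/p}
 +64\,b\,\frac{1+\xi(Y)/p}{T}.
$$
By Fubini's theorem, the first term has $L_p$ norm at most $C\sigma_p(X)$. For
the second, put $s=(r+p)/2$ and $q=p(r+p)/(r-p)$, so that $1/s+1/q=1/p$. The
tail bound for $\xi(Y)$ gives $\|\xi(Y)\|_{L_q}\leq\Gamma(q+1)^{1/q}\leq q$, and
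(\ref{eq:T}) gives $\|1/T\|_{L_s}\leq r/(r-s)$. By H\"older's inequality,
$$
 \left\|\frac{1+\xi(Y)/p}{T}\right\|_{L_p}
 \leq\Big(1+\frac qp\Big)\frac r{r-s}=4\Big(\frac r{r-p}\Big)^2.
$$
Letting $b$ decrease to $M_{-2p}(Y)$, we arrive at
$$
 M_p(X)\leq C\sigma_p(X)+256\Big(\frac r{r-p}\Big)^2M_{-2p}(Y).
$$
Finally, $\E T^{2p}\leq3^{2p}$ by (\ref{eq:T}), so the Cauchy--Schwarz
inequality yields
$$
 \E\|X\|^{-p}=\E\big(T^p\|Y\|^{-p}\big)\leq3^p\big(\E\|Y\|^{-2p}\big)^{1/2}.
$$
In other words $M_{-2p}(Y)\leq3M_{-p}(X)$, and the theorem follows since
$768\leq C$.
\qed

\section{Upper and lower moment estimates}

\begin{corollary}\label{cor:both}
Let $1\leq p<r$ and let $X$ be a $(-1/r)$-concave random vector in a finite
dimensional normed space. Then
\begin{equation}\label{eq:final1}
 (\E\|X\|^p)^{1/p}\leq C\left(\Big(\frac r{r-p}\Big)^2\,\E\|X\|+\sigma_p(X)\right)
\end{equation}
and
\begin{equation}\label{eq:final2}
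 (\E\|X\|^{-p})^{-1/p}\geq\frac1C\Big(\frac r{r-p}\Big)^{-2}
 \big(\E\|X\|-C\sigma_p(X)\big).
\end{equation}
If $r\geq(1+\eps)p$, then $r/(r-p)$ may be replaced by $1+1/\eps$ in both.
\end{corollary}

\noindent{\bf Proof. }
Combine Theorem~\ref{thm:main} with the left and the right inequality of
(\ref{eq:jensen}), respectively.
\qed

\medskip

\noindent{\bf Remark. }
For the Euclidean norm, (\ref{eq:final1}) gives Theorem~6 of \cite{source} (in
the arXiv numbering), where the coefficient of the mean is of order
$(\frac r{r-1})^3(\frac r{r-p})^4$. The range $0<p<1$ of that theorem is
Jensen's inequality. Likewise, (\ref{eq:final2}) gives the estimate for
$p\geq1$ in Theorem~14 there, which is stated for centered $X$ and
$p<\frac12\dim E$, with a factor of order at most
$(\frac r{r-1})^{-3}(\frac r{r-p})^{-3}$. (Its supplement for $p<1$ involves no
weak moments and is read off there from earlier results; we do not revisit it.)

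Log-concave vectors are $(-1/r)$-concave for every $r$, so letting
$r\to\infty$ gives (\ref{eq:pos}) and (\ref{eq:neg}) for them, in every norm,
with absolute constants. The argument does not give the value $C_1=1$ of
\cite{Zh}.

\section{Appendix}

The comparison below is an instance of the crossing argument of Karlin and
Novikoff \cite{KN}; see also Whitt \cite{Wh}. We include the proof for
completeness.

\begin{lemma}\label{lem:gamma}
Let $r>1$ and let $T>0$ have mean $1$ and density $\rho(t)=t^{r-1}h(t)$, where
$h$ is positive and log-concave on $(0,\infty)$. If $q>-r$ and $|q|\geq1$, then
$$
 \E T^q\leq\frac{\Gamma(r+q)}{r^q\,\Gamma(r)}\leq\Big(1+\frac qr\Big)^q.
$$
\end{lemma}

\noindent{\bf Proof. }
The gamma density $\rho_0(t)=r^rt^{r-1}e^{-rt}/\Gamma(r)$ also has mean $1$, so
$\int\ell\,(\rho-\rho_0)=0$ for every affine function $\ell$. Its $q$-th moment
is the middle term above. Suppose that $\rho\neq\rho_0$. As $\rho/\rho_0$ is
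log-concave, the set $\{\rho>\rho_0\}$ is an interval $(t_1,t_2)$, neither empty
nor all of $(0,\infty)$. In fact $0<t_1<t_2<\infty$, since otherwise one of the
functions $(t-t_i)(\rho-\rho_0)$ would have constant sign and a non-zero
integral. Let $\ell$ be the affine function that agrees with the convex
function $t^q$ at $t_1$ and $t_2$. Then $(t^q-\ell)(\rho-\rho_0)\leq0$
everywhere, and integration gives the first inequality.

For the second, let $Z$ have density $t^{r+q-1}e^{-t}/\Gamma(r+q)$. The function
$t^{-q}$ is convex as well, so
$\Gamma(r)/\Gamma(r+q)=\E Z^{-q}\geq(\E Z)^{-q}=(r+q)^{-q}$.
\qed

\begin{thebibliography}{99}

\bibitem{source} R.~Adamczak, O.~Gu\'edon, R.~Lata{\l}a, A.~E.~Litvak,
K.~Oleszkiewicz, A.~Pajor and N.~Tomczak-Jaegermann,
\emph{Moment estimates for convex measures}, Electron. J. Probab. {\bf 17}
(2012), no.~101, 1--19; arXiv:1207.6618.

\bibitem{short} R.~Adamczak, R.~Lata{\l}a, A.~E.~Litvak, K.~Oleszkiewicz,
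A.~Pajor and N.~Tomczak-Jaegermann, \emph{A short proof of Paouris'
inequality}, Canad. Math. Bull. {\bf 57} (2014), 3--8.

\bibitem{An} T.~W.~Anderson, \emph{The integral of a symmetric unimodal
function over a symmetric convex set and some probability inequalities},
Proc. Amer. Math. Soc. {\bf 6} (1955), 170--176.

\bibitem{Bo1} C.~Borell, \emph{Convex measures on locally convex spaces},
Ark. Mat. {\bf 12} (1974), 239--252.

\bibitem{Bo2} C.~Borell, \emph{Convex set functions in $d$-space},
Period. Math. Hungar. {\bf 6} (1975), 111--136.

\bibitem{FMW} M.~Fradelizi, M.~Madiman and L.~Wang, \emph{Optimal concentration
of information content for log-concave densities}, High Dimensional
Probability VII, Progr. Probab. {\bf 71}, Birkh\"auser, 2016, 45--60.

\bibitem{Go} Y.~Gordon, \emph{Some inequalities for Gaussian processes and
applications}, Israel J. Math. {\bf 50} (1985), 265--289.

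\bibitem{KN} S.~Karlin and A.~Novikoff, \emph{Generalized convex inequalities},
Pacific J. Math. {\bf 13} (1963), 1251--1279.

\bibitem{KV} B.~Klartag and R.~Vershynin, \emph{Small ball probability and
Dvoretzky's theorem}, Israel J. Math. {\bf 157} (2007), 193--207.

\bibitem{La} R.~Lata{\l}a, \emph{Weak and strong moments of random vectors},
Banach Center Publ. {\bf 95} (2011), 115--121.

\bibitem{MP} V.~D.~Milman and A.~Pajor, \emph{Entropy and asymptotic geometry
of non-symmetric convex bodies}, Adv. Math. {\bf 152} (2000), 314--335.

\bibitem{Pa} G.~Paouris, \emph{Concentration of mass on convex bodies},
Geom. Funct. Anal. {\bf 16} (2006), 1021--1049.

\bibitem{Pa2} G.~Paouris, \emph{Small ball probability estimates for
log-concave measures}, Trans. Amer. Math. Soc. {\bf 364} (2012), 287--308.

\bibitem{Pr} A.~Pr\'ekopa, \emph{On logarithmic concave measures and
functions}, Acta Sci. Math. (Szeged) {\bf 34} (1973), 335--343.

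\bibitem{Wh} W.~Whitt, \emph{Uniform conditional variability ordering of
probability distributions}, J. Appl. Probab. {\bf 22} (1985), 619--633.

\bibitem{Zh} H.~Zhang, \emph{Weak and strong moments of log-concave measures},
preprint (2026), arXiv:2611.18867.

\end{thebibliography}

\end{document}
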